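\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\pp}{\partial}
\newcommand{\GG}{\Gamma\backslash G}
\DeclareMathOperator{\td}{tr.deg.}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\im}{Im}

\title{Ax-Schanuel with derivatives and the Maass forms of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Ax-Schanuel theorem with derivatives for the Laplace eigenfunctions of a closed hyperbolic surface. Along any analytic arc that does not lie on a mirror, the coordinates and all the derivatives of any number of linearly independent nonconstant eigenfunctions satisfy at most one algebraic relation. We also prove the Ax-Lindemann-Weierstrass theorem with derivatives, in any number of arguments, for the Maass cusp forms of any lattice in $PSL_2(\RR)$. The proofs combine boundary values in the complex domain, unipotent dynamics and differential algebra. As a consequence, nodal lines other than mirrors satisfy no algebraic differential equation.
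\end{abstract}

\maketitle

\section{Introduction}

This paper extends the functional transcendence theory of Fuchsian groups from automorphic functions to Maass forms. Let $\Gamma$ be a lattice in $G=PSL_2(\RR)$, and let $\HH$ and $\HH^-$ be the upper and lower half planes. By a \emph{Maass form} we mean a bounded $\Gamma$-invariant function on $\HH$ satisfying
\[y^2(\pp_x^2+\pp_y^2)\phi+\lambda\phi=0,\qquad \lambda>0.\]
This covers all Maass cusp forms and, when $\Gamma$ is cocompact, all nonconstant eigenfunctions. A Maass form is the restriction to $w=\bar z$ of a holomorphic function $\phi(z,w)$ on $\HH\times\HH^-$.

Let $\Comm(\Gamma)$ be the commensurator of $\Gamma$ in $PGL_2(\RR)$. A curve in $\HH\times\HH^-$ is \emph{special} if it has the form $w=\sigma z$, where $\sigma\in\Comm(\Gamma)$ has negative determinant. Our main result is an Ax-Schanuel theorem with derivatives.

\begin{thm}\label{AS}
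Let $\Gamma$ be cocompact and let $\phi_1,\dots,\phi_r$ be linearly independent Maass forms. Let $Y\subset\HH\times\HH^-$ be an irreducible germ of complex analytic curve on which $z$ and $w$ are nonconstant, and which does not lie on a special curve. Then for every $N$ the $r(2N+1)+2$ functions
\[z,\quad w,\quad \phi_j,\quad \pp_z^k\phi_j,\quad \pp_w^k\phi_j\qquad(1\le j\le r,\ 1\le k\le N),\]
restricted to $Y$, generate a field of transcendence degree at least $r(2N+1)+1$ over $\CC$.
\end{thm}

Mixed derivatives are omitted because the eigenvalue equation determines them. One relation must be allowed, since it can be used to define $Y$. Special curves must be excluded: if a reflection normalizes $\Gamma$, then all odd eigenfunctions vanish on its axis.

For algebraic arguments we can treat every lattice and any number of variables. Call functions $t_1,\dots,t_m$ \emph{geodesically independent} if they are nonconstant and $t_a\ne\sigma t_b$ for all $a\ne b$ and $\sigma\in\Comm(\Gamma)$.

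\begin{thm}\label{ALW}
Let $\phi_1,\dots,\phi_r$ be linearly independent Maass forms for a lattice $\Gamma$. Let $W$ be an irreducible complex algebraic variety and let $z_1,w_1,\dots,z_n,w_n\in\CC(W)$ be geodesically independent. Suppose that every pair $(z_a,w_a)$ lies in $\HH\times\HH^-$ at some smooth point $P\in W$. Then the germs at $P$ of
\[\phi_j(z_a,w_a),\quad(\pp_z^k\phi_j)(z_a,w_a),\quad(\pp_w^k\phi_j)(z_a,w_a)\qquad(j\le r,\ a\le n,\ k\ge1)\]
are algebraically independent over $\CC(W)$.
\end{thm}

Theorem \ref{ALW} is modeled on the theorem of Casale, Freitag and Nagloo \cite{CFN} for the uniformizers of genus zero Fuchsian groups, which built on work of Nishioka \cite{Ni} and extended Pila's theorem for the $j$-function \cite{Pi}. Theorem \ref{AS} belongs to the line that begins with Ax \cite{Ax} and includes the Ax-Schanuel theorems for the $j$-function \cite{PT}, for Shimura varieties \cite{MPT} and for flat connections \cite{BCFN,BT}.

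In all of these works the function and its derivatives generate a field of finite transcendence degree. The graph is then a leaf of an algebraic foliation on a finite dimensional variety, and one can use differential Galois theory or o-minimality. Theorem \ref{ALW} shows that no such variety exists for a Maass form, so a different method is needed.

Theorem \ref{AS} has concrete consequences on the real surface. A \emph{mirror} is the axis of a reflection of $\HH$ that commensurates $\Gamma$. We write $\pp_\nu$ for the normal derivative.

\begin{cor}\label{real}
Let $\Gamma$ and $\phi_1,\dots,\phi_r$ be as in Theorem \ref{AS}, and let $y=\eta(x)$ be a real analytic arc in $\HH$ that does not lie on a mirror. Then the $2r+1$ functions $\eta$, $\phi_j$, $\pp_\nu\phi_j$ on the arc have differential transcendence degree at least $2r$ over $\CC(x)$. In particular:
\begin{enumerate}
\item at most one of the $2r$ functions $\phi_j$, $\pp_\nu\phi_j$ is constant on the arc;
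\item if one of them is constant, then $\eta$ satisfies no algebraic differential equation.
\end{enumerate}
\end{cor}

Part (1) bears on the question of which curves can lie in the nodal sets of infinitely many eigenfunctions. Bourgain and Rudnick \cite{BoRu} answered it for the flat two-torus, and Toth and Zelditch \cite{TZ} discuss it in general. On hyperbolic surfaces, nodal curves of constant curvature were studied by Jung \cite{Ju} and by Judge and Mondal \cite{JM}.

We now outline the proof of Theorem \ref{AS}. As $w$ tends to the real line, $\pp_z\phi(z,w)$ converges to a holomorphic function of $z$, which we call a boundary function. Suppose that $Y$ satisfies two relations. Following $Y$ to infinity and rescaling, we obtain limit curves along which two boundary functions are differentially dependent. A maximum principle and Ratner's theorem show that uncountably many of these curves are transcendental. Such a family has an infinitesimal deformation, on which the eigenvalue equation acts by integration. A differential algebraic argument then shows that the curves are algebraic after all.

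Several ingredients are borrowed. The holomorphic extension goes back to the Riemann-Vekua representation; its use for automorphic forms, with logarithmic bounds, is due to Bernstein and Reznikov \cite{BR} and Kr\"otz and Stanton \cite{KS}. Rescaling at the boundary was used for Ax-Lindemann problems by Mok \cite{Mok}. The study of relations through an infinitesimal action of $PSL_2$ is suggested by \cite{CFN}.

We do not prove the common generalization of our two theorems, namely Ax-Schanuel in several arguments, nor Theorem \ref{AS} for groups with cusps.

\section{The basic theory}

We write $\phi=(\phi_1,\dots,\phi_r)$ and let $\Lambda$ be the diagonal matrix of the eigenvalues. The matrices
\[C_k=\Lambda+k(k-1),\qquad k\in\ZZ,\]
are all invertible. Independence of vector valued functions always refers to their components. Let $B\subset G$ be the group of affine maps and $U\subset B$ the group of translations, and put $J(u)=-u$. For $z\in\HH$, let $b_z\in B$ send $i$ to $z$. For $w\in\HH^-$, let $b_w\in B$ send $-i$ to $w$.

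Conjugating by $J$ exchanges the roles of $z$ and $w$. We often prove a statement for one variable and use it for both.

\subsection{Holomorphic extension}

\begin{lem}\label{extension}
The form $\phi$ extends to a holomorphic function on $\HH\times\HH^-$, invariant under the diagonal action of $\Gamma$, and
\begin{equation}\label{wave}
\pp_z\pp_w\phi=\frac{\Lambda\phi}{(z-w)^2}.
\end{equation}
If $d$ denotes hyperbolic distance, then
\begin{equation}\label{bounds}
|\phi(z,w)|\ll 1+d(z,\bar w),\qquad |\pp_z\phi|\ll\frac1{\im z},\qquad|\pp_w\phi|\ll\frac1{|\im w|}.
\end{equation}
\end{lem}

\begin{proof}
We may take $r=1$ and $\lambda=s(1-s)$. For $z,\zeta\in\HH$ and $w,\xi\in\HH^-$ put
\[R={}_2F_1(s,1-s;1;u),\qquad u=\frac{(z-\zeta)(w-\xi)}{(z-w)(\zeta-\xi)}.\]
The pairs $\{z,\zeta\}$ and $\{w,\xi\}$ are disjoint and cannot separate each other on a circle. Hence $u\notin[1,\infty)$ and $R$ is holomorphic. It is the continuation of the spherical function, so it solves \eqref{wave} in $(\zeta,\xi)$. The form $R\phi_\zeta\,d\zeta+\phi R_\xi\,d\xi$ is therefore closed on the real locus $\xi=\bar\zeta$. Define
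\[\phi(z,w)=\phi(\bar w)+\int_{\bar w}^{z}R\phi_\zeta\,d\zeta+\phi R_\xi\,d\bar\zeta.\]
Since $R=1$ when $\zeta=z$ or $\xi=w$, this is holomorphic in $(z,w)$. It equals $\phi$ when $w=\bar z$, so invariance and \eqref{wave} follow by analytic continuation.

The construction commutes with $G$, and the hyperbolic gradient of $\phi$ on $\HH$ is bounded by elliptic regularity. For the estimates we may thus take $w=-i$ and $z=iT$ with $T\ge1$. At $\zeta=it$, $1\le t\le T$, we have $0\le u\le\frac12$ and $|u_\xi|\le 1/(2t)$. This gives the first bound. Integrating \eqref{wave} from $z=i$ to $z=iT$ gives the third, and the second is symmetric.
\end{proof}

Put $\phi^{[0]}=\phi$ and, for $k\ge0$,
\[\phi^{[k+1]}=\Big(\pp_z+\frac{2k}{z-w}\Big)\phi^{[k]},\qquad \phi^{[-k-1]}=\Big(\pp_w+\frac{2k}{w-z}\Big)\phi^{[-k]}.\]
These are the Maass raising and lowering operators. Induction from \eqref{wave} gives
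\begin{equation}\label{ladder}
\pp_w\phi^{[k]}=\frac{C_k\phi^{[k-1]}}{(z-w)^2},\qquad \pp_z\phi^{[-k]}=\frac{C_k\phi^{[1-k]}}{(z-w)^2}\qquad(k\ge1).
\end{equation}
Over $\CC(z,w)$, the $\phi^{[k]}$ with $|k|\le N$ and the derivatives in Theorem \ref{AS} differ by a triangular change of variables. For $g\in G$ write $\phi^g(z,w)=\phi(gz,gw)$. Then
\[(\phi^g)^{[k]}(z,w)=g'(z)^k\phi^{[k]}(gz,gw),\qquad(\phi^g)^{[-k]}(z,w)=g'(w)^k\phi^{[-k]}(gz,gw).\]

\subsection{Boundary functions}

For $g\in G$ define holomorphic functions $f_g$ on $\HH$ and $h_g$ on $\HH^-$ by
\[f_g'(z)=\lim_{w\to\infty}\pp_z\phi^g(z,w),\qquad h_g'(w)=\lim_{z\to\infty}\pp_w\phi^g(z,w),\qquad f_g(i)=h_g(-i)=0.\]

\begin{lem}\label{boundary}
These limits exist, uniformly in $g$ and locally uniformly in the remaining variable. Moreover, let $n_\delta(z)=z/(1-\delta z)$ with $\delta$ real and small. Then, locally uniformly in $z$,
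\begin{equation}\label{variation}
f'_{gn_\delta}=f_g'+\delta\big((z^2f_g')'+\Lambda f_g\big)+c+O\big(\delta^2\log|\delta|^{-1}\big),
\end{equation}
where $c=O(|\delta|\log|\delta|^{-1})$ is a constant vector.
\end{lem}

\begin{proof}
For small $s\in\HH^-$ put $\Psi(z,s)=\phi^g(z,-1/s)$. Then
\[\pp_s\pp_z\Psi=\frac{\Lambda\Psi}{(1+sz)^2},\qquad|\Psi|\ll\log|\im s|^{-1}.\]
So $\pp_z\Psi$ extends continuously to real $s$, with modulus of continuity $O(\delta\log\delta^{-1})$. This proves the first claim.

On the half circle from $0$ to $\delta$ we have $\Psi(z,s)=\Psi(i,s)+f_g(z)+O(|\delta|\log|\delta|^{-1})$. Integrating along it gives
\[\pp_z\Psi(z,\delta)=f_g'+\delta\Lambda f_g+\Lambda\int_0^\delta\Psi(i,s)\,ds+O\big(\delta^2\log|\delta|^{-1}\big).\]
Finally, $f'_{gn_\delta}(z)=(1-\delta z)^{-2}(\pp_z\Psi)(n_\delta z,\delta)$.
\end{proof}

Let $k\ge1$. The lemma shows that $\phi^{[k]}(z,w)$ extends continuously to $w\in\RR\cup\{\infty\}$, and that $f_g^{(k)}(z)=(\phi^g)^{[k]}(z,\infty)$. The function $g\mapsto f_g^{(k)}(i)$ is continuous and bounded on $\GG$, and
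\begin{equation}\label{scale}
(\im z)^kf_g^{(k)}(z)=f^{(k)}_{gb_z}(i).
\end{equation}
By ergodicity of the geodesic flow, for each $g$ and almost every real $x$, the points $\Gamma gb_{x+iy}$ accumulate on all of $\GG$ as $y\to0$. We call such $x$ \emph{transitive} for $g$.

\subsection{Some differential algebra}

Let $\mathcal M$ be the field of meromorphic functions on a disc with coordinate $t$. Let $(z_a,w_a)$, $a=1,\dots,n$, be holomorphic maps from the disc to $\HH\times\HH^-$. In the module of K\"ahler differentials $\Omega_{\mathcal M/\CC}$ put
\[\theta_{a,k}=d\phi^{[k]}-\pp_z\phi^{[k]}\,dz_a-\pp_w\phi^{[k]}\,dw_a,\]
where all functions are evaluated at $(z_a,w_a)$. These forms vanish on $d/dt$. A \emph{contact relation} is a nontrivial identity $\sum\ell_{a,k}\cdot\theta_{a,k}=0$ with $\ell_{a,k}\in\mathcal M^r$. If it involves $a=1$, its \emph{order} is the largest $k\in\ZZ$ with $\ell_{1,k}\ne0$.

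\begin{lem}\label{contact}
If $z_1$ is nonconstant and there is a contact relation of order $m$, then there is one of order $m+1$.
\end{lem}

\begin{proof}
Take the Lie derivative along $d/dt$. By \eqref{ladder} and the definition of $\phi^{[k]}$, it sends $\theta_{a,k}$ to a combination of $\theta_{a,k-1}$, $\theta_{a,k}$ and $\theta_{a,k+1}$. The coefficient of $\theta_{a,k+1}$ is $z_a'$ if $k\ge0$, and $z_a'C_{-k}(z_a-w_a)^{-2}$ if $k<0$.
\end{proof}

\begin{fact}[Ostrowski, see \cite{Ko}]\label{ost}
Let $K\subset\tilde K$ be differential fields of characteristic zero with the same constants $K_0$. If elements of $\tilde K$ whose derivatives lie in $K$ are algebraically dependent over $K$, then a nontrivial $K_0$-linear combination of them lies in $K$.
\end{fact}

\section{Algebraic independence of the boundary functions}

\begin{prop}\label{indep}
The functions $g\mapsto f_g^{(k)}(i)$, $k\ge1$, are algebraically independent on $\GG$.
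\end{prop}

\begin{proof}
First suppose that $c\in\CC^r$ and that $c\cdot h_g'(-i)=0$ for all $g$. Then $z\mapsto c\cdot\pp_w\phi(z,w)$ has zero boundary values, so it vanishes. By \eqref{wave} we get $c\cdot\Lambda\phi=0$, and hence $c=0$.

Next let $I$ be the ideal of polynomials $P(X_{j,k})$, $k\ge1$, with $P(\phi_j^{[k]})=0$ on $\HH\times\HH^-$. We claim that $I=0$. Consider the derivation
\[\mathcal L=\sum_j\sum_{k\ge2}\big(\lambda_j+k(k-1)\big)X_{j,k-1}\frac{\pp}{\pp X_{j,k}}.\]
Take $P\in I$ and differentiate in $w$. By \eqref{ladder} we get $a_0+\sum_ja_j\phi_j=0$, where $a_0$ and $a_j$ are the values of $\mathcal LP$ and $\lambda_j\,\pp P/\pp X_{j,1}$.

Fix $z$ and let $w=x-iy$. The functions $a_0,a_j$ are continuous up to $y=0$, and their $w$-derivatives are $O(\log y^{-1})$. Differentiating once more and multiplying by $y$ gives
\[\sum_ja_j(z,x)\,y\,\pp_w\phi_j(z,x-iy)\longrightarrow0\qquad(y\to0).\]
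Here $y\,\pp_w\phi(z,w)=h'_{b_w}(-i)+o(1)$ by Lemma \ref{boundary}. If $x$ is transitive for the identity, the first paragraph gives $a_j(z,x)=0$. Hence $a_j=0$ identically, and then $a_0=0$.

So $I$ is stable under $\mathcal L$ and the $\pp/\pp X_{j,1}$. Taking brackets, it is stable under every $\pp/\pp X_{j,k}$. Since $1\notin I$, the claim follows.

Finally, suppose that $P(f_g^{(k)}(i))=0$ for all $g$, and give $X_{j,k}$ weight $k$. The function $\im z$ is transcendental over the holomorphic functions. So by \eqref{scale}, each homogeneous part $Q$ of $P$ satisfies $Q(f_g^{(k)}(z))=0$ for all $g$ and $z$. Then $Q(\phi^{[k]}(z,w))$ vanishes for real $w$, hence everywhere, and $Q=0$.
\end{proof}

For $k<0$, let $f_g^{(k)}$ denote the iterated primitives of $f_g$ vanishing at $i$.

\begin{cor}\label{wild}
Fix $g\in G$.
\begin{enumerate}
\item The $f_g^{(k)}$, $k\ge1$, are algebraically independent over the ring of holomorphic functions on $\HH$ that extend continuously to a given real interval.
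\item The $f_g^{(k)}$, $k\in\ZZ$, are algebraically independent over $\CC(z)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take a relation, of top weight $m$. Choose a transitive $x$ in the interval at which some coefficient of weight $m$ is nonzero. Evaluate at $x+iy$, multiply by $y^m$ and let $y\to0$. By \eqref{scale} this contradicts Proposition \ref{indep}.

(2) Let $K=\CC(z,f_g',f_g'',\dots)$. The iterated primitives differ from the functions $\int z^jf_g'\,dz$ by a triangular change of variables. By Fact \ref{ost}, a dependence gives $\pi\cdot f_g'=H'$ with $0\ne\pi\in\CC[z]^r$ and $H\in K$. If $H\notin\CC(z)$, then $H'$ involves some $f_g^{(k)}$ with $k\ge2$. So $H\in\CC(z)$, which contradicts (1).
\end{proof}

We also need to compare two boundary points.

\begin{prop}\label{two}
Let $x,\tilde x\in\RR\cup\{\infty\}$ be distinct. Then $\pp_z\phi(z,x)$ and $\pp_z\phi(z,\tilde x)$ are differentially independent over $\CC(z)$.
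\end{prop}

\begin{proof}
After conjugating $\Gamma$, take $x=\infty$ and $\tilde x=0$. Call the two functions $F$ and $\tilde F$. Put $u=z/(z-w)$ and, for a polynomial $\chi$,
\[T_j(\chi)(z)=\int_0^1\phi_j(z,w)\chi(u)\,du.\]
By \eqref{wave} we have $\pp_u(z\,\pp_z\phi)=\Lambda\phi$, and also $w\pp_w=u(u-1)\pp_u$. Hence $z(\tilde F_j-F_j)=\lambda_jT_j(1)$, and integration by parts gives
\[z\frac{d}{dz}T_j(\chi)=zF_j\int_0^1\chi+T_j(M_j\chi),\qquad M_j\chi=\lambda_j\int_u^1\chi+\big(u(1-u)\chi\big)'.\]
Both $M_j$ and its transpose $\psi\mapsto\lambda_j\int_0^u\psi-u(1-u)\psi'$ raise degrees by exactly one. In particular, it is enough to prove that the $F^{(k)}$ and the $T_j(u^k)$ are algebraically independent over $\CC(z)$.

Suppose not. Then there is a nontrivial relation between differentials over $\CC(z)$,
\[\sum_k\ell_k\cdot dF^{(k)}+\sum_jdT_j(\chi_j)=0.\]
Here the $\chi_j$ have meromorphic coefficients and $dT_j$ is extended linearly. Apply the Lie derivative along $z\,d/dz$ repeatedly. If no term $dF^{(k)}$ ever appears, then by induction $\int_0^1M_j^n\chi_j\,du=0$ for all $n$ and $j$. Each $\chi_j$ is then orthogonal to all polynomials, and the relation is trivial.

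So such a term appears, and from then on its order increases at each step. The $F^{(k)}$ therefore satisfy infinitely many independent relations over the field generated by $z$ and the $T_j(\chi)$. Removing the $r$ generators $T_j(1)$, we still have a relation over the field generated by $z$ and the $T_j(\chi)$ with $\int_0^1\chi=0$. For such $\chi$,
\[T_j(\chi)=\int_{-i\infty}^0\big(\phi_j(z,w)-\phi_j(z,-i)\big)\chi(u)\frac{z\,dw}{(z-w)^2}.\]
The difference in the integrand is continuous up to real $z$, and it is $O(|\log|w||)$ by \eqref{bounds}. So $T_j(\chi)$ extends continuously to $z>0$. This contradicts Corollary \ref{wild}(1).
\end{proof}

\section{The Ax-Lindemann-Weierstrass theorem}

The next lemma is a variant of results of Shah \cite{Sh} and Yang \cite{Ya} on expanding curves. The proof follows the linearization method of \cite{DM}.

\begin{lem}\label{dense}
Let $\Gamma_1,\dots,\Gamma_m$ be lattices in $G$, and let $\tau_1,\dots,\tau_m$ be real analytic functions with positive derivative on an interval $I$. Suppose that $\tau_b\ne\sigma\tau_a$ whenever $a\neq b$, $\sigma\in G$, and $\sigma\Gamma_a\sigma^{-1}$ is commensurable with $\Gamma_b$. Let $g_a(x,y)\in B$ be the map $u\mapsto\tau_a(x)+y\tau_a'(x)u$. Then the points $(\Gamma_ag_a(x,y))_a$, with $x\in I$, accumulate on all of $\prod_a\Gamma_a\backslash G$ as $y\to0$.
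\end{lem}

\begin{proof}
Lift all matrices to $SL_2(\RR)$. For every $\sigma$ and $y$, the entries of
\[E_\sigma(x)=g_b(x,y)^{-1}\sigma g_a(x,y)-1\]
lie in a fixed finite dimensional space of analytic functions of $x$. By \cite[Proposition 3.4]{KM}, after shrinking $I$ there are $C,\alpha>0$ such that, for every interval $I'\subset I$,
\begin{equation}\label{good}
\big|\{x\in I':\|E_\sigma(x)\|<\epsilon\sup\nolimits_{I'}\|E_\sigma\|\}\big|\le C\epsilon^\alpha|I'|.
\end{equation}

Average our points over $x\in I$ and $\log y\in[-T,0]$, and let $\mu$ be a limit measure as $T\to\infty$. By mixing, its marginals are the Haar probability measures. It is invariant under simultaneous dilations. It is also invariant under the diagonal action of $U$, because $g_a(x,y)^{-1}g_a(x+sy,y)$ tends to translation by $s$.

By Ratner's theorem \cite{Ra1}, each $U$-ergodic component of $\mu$ is the invariant measure on a closed orbit of a connected subgroup. This subgroup surjects onto each factor. By Goursat's lemma, either the component is the product measure, or its projection to some pair of factors is carried by
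\[Z_{\sigma,u}=\{(\Gamma_ag,\Gamma_b\sigma gu):g\in G\},\]
with $u\in U$ and $\sigma$ as in the statement. There are countably many such $\sigma$. Dilations contract $u$ to $1$, so $\bigcup_uZ_{\sigma,u}$ has the same measure as $Z_{\sigma,1}$. It remains to show that each $Z_{\sigma_0,1}$ has measure zero.

Let $\sigma$ range over the discrete set $\Gamma_b\sigma_0\Gamma_a$, and fix a compact set $L\subset\Gamma_a\backslash G$. Choose a small $\epsilon_0$ so that, whenever $\Gamma_ag_a(x,y)\in L$, at most one $\sigma$ has $\|E_\sigma(x)\|<\epsilon_0$.

For small $y$, no $\sigma$ has $\|E_\sigma\|<\epsilon_0$ on all of $I$. Otherwise $\tau_b-\sigma\tau_a=O(y)$ on $I$ along a sequence $y\to0$. The corresponding $\sigma$ would converge, so they would be eventually constant, and $\tau_b=\sigma\tau_a$.

Now fix a small $y$, and consider the $x$ for which $\Gamma_ag_a(x,y)\in L$ and $\|E_\sigma(x)\|<\epsilon\epsilon_0$ for some $\sigma$. To each such $x$ attach its component in $\{\|E_\sigma\|<\epsilon_0\}$. On each of these intervals the supremum of $\|E_\sigma\|$ is $\epsilon_0$. Each contains a point that lies in no other, so no three of them overlap. By \eqref{good}, our set of $x$ has measure at most $2C\epsilon^\alpha|I|$. Let $\epsilon\to0$, and then let $L$ grow.
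\end{proof}

\begin{proof}[Proof of Theorem \ref{ALW}]
Suppose that there is a relation. Since $\Comm(\Gamma)$ is countable, we can restrict to a very general curve through a very general point near $P$. So assume that $W$ is a smooth projective curve. Discard arguments until the relation cannot be achieved with fewer. Differentiating a relation of least degree gives an identity $\sum\ell_{a,k}\cdot\theta_{a,k}+c\,dt=0$, and contraction with $d/dt$ shows that $c=0$. By minimality, this contact relation involves every argument.

The relations persist on the component of the set where all $(z_a,w_a)$ lie in $\HH\times\HH^-$. The boundary of this component is an infinite semialgebraic set. Near a general boundary point, choose a coordinate $t=x+iy$ in which the component contains the upper half disc. A nonempty set $E$ of the $2n$ functions are real for $y=0$, with nonzero derivative, and the others are not real there. By symmetry assume that $z_1\in E$.

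For $k\ge1$, call $\phi^{[k]}(z_a,w_a)$ \emph{fast} if $z_a\in E$, and call $\phi^{[-k]}(z_a,w_a)$ fast if $w_a\in E$. Call the other $\phi^{[\pm k]}(z_a,w_a)$ \emph{slow}. Slow functions are continuous up to $y=0$.

By Lemma \ref{contact}, the fast functions satisfy infinitely many independent relations over the field generated by $\CC(W)$, the slow functions and the $\phi(z_a,w_a)$. The last are finite in number, so we may omit them. After shrinking the half disc, we get a relation among the fast functions whose coefficients are holomorphic and continuous up to $y=0$.

Give $\phi^{[\pm k]}$ weight $k$, and let $m$ be the top weight of this relation. Choose a real $x_0$ at which some coefficient of weight $m$ is nonzero and $z_a\ne w_a$ for all $a$. If $z_a\in E$, Lemma \ref{boundary} gives
\[\big(yz_a'(x)\big)^k\phi^{[k]}(z_a,w_a)=f^{(k)}_{g}(i)+o(1)\qquad(t\to x_0),\]
where $g(u)=z_a(x)+yz_a'(x)u$. There is a symmetric formula for $w_a\in E$.

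Apply Lemma \ref{dense} on small intervals around $x_0$. We use the functions $z_a\in E$ with the lattice $\Gamma$, and the functions $-w_a$, for $w_a\in E$, with the lattice $J\Gamma J$. Multiplying the relation by $y^m$ and letting $t\to x_0$, we find a nonzero polynomial relation on $(\GG)^E$ among the functions $f_g^{(k)}(i)$ or $h_g^{(k)}(-i)$ of the separate factors. This contradicts Proposition \ref{indep}.
\end{proof}

\section{Limits of an overdetermined curve}\label{limits}

From now on $\Gamma$ is cocompact and $Y$ is a counterexample to Theorem \ref{AS}.

\subsection{Frames and leaves}

On $Y$ there are two independent linear relations among $dz$, $dw$ and the $d\phi^{[k]}$. Write each as $\sum\ell_k\cdot\theta_k+a\,dz+b\,dw=0$. Contraction with $d/dz$ gives $a+b\,dw/dz=0$, so some combination of the two is a contact relation. By Lemma \ref{contact}, the number of independent relations among $z$, $w$ and the $\phi^{[k]}$, $|k|\le N$, tends to infinity with $N$.

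Let $V\subset\CC^{2rN}$ be the Zariski closure of the set of points
\[\big(a^k\phi^{[k]}(z,w),\ b^k\phi^{[-k]}(z,w)\big)_{1\le k\le N},\qquad (z,w)\in Y,\quad a,b\in\CC^*.\]
We fix $N$ so large that $V$ has codimension at least $2$. Put
\begin{align*}
A&=\{(z,w):(\phi^{[k]}(z,w),\phi^{[-k]}(z,w))_k\in V\},\\
A_{p,q}&=\{(z,w):(f_p^{(k)}(z),h_q^{(k)}(w))_k\in V\}\qquad(p,q\in G).
\end{align*}
These are proper analytic subsets of $\HH\times\HH^-$, by Theorem \ref{ALW} and Corollary \ref{wild}. The set $A$ is $\Gamma$-invariant. We replace $Y$ by the irreducible component of $A$ containing it, so that $\Gamma Y$ is a closed analytic curve.

Let
\[\rho=\log\frac{|z-w|^2}{\im z\,|\im w|}=2\log\Big(2\cosh\frac{d(z,\bar w)}2\Big),\qquad\omega=i\pp\bar\pp\rho.\]
The form $\omega$ is a multiple of the sum of the two Poincar\'e forms. The function $\rho$ is proper modulo $\Gamma$, and by the maximum principle it is unbounded on $Y$.

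Suppose that $d(z,\bar w)=\log\epsilon^{-1}>0$. There is a unique $p\in G$ with $p(i)=z$ and $p(i/\epsilon)=\bar w$. Define $q\in G$ by $q(u)=p(-1/(\epsilon u))$, so that $q(i)=\bar w$ and $q(i/\epsilon)=z$. We call $(\Gamma p,\Gamma q)$ the \emph{frame} of $(z,w)$. Let $\cK\subset(\GG)^2$ be the set of limits of frames of points of $Y$ with $\rho\to\infty$. It is compact and nonempty.

Consider such a sequence of frames $(\Gamma p_n,\Gamma q_n)\to(\Gamma p,\Gamma q)$, and let $Y_n=\{(z,w):(p_nz,q_nw)\in Y\}$. For $k\geq1$, Lemma \ref{boundary} gives
\begin{equation}\label{uv}
\begin{aligned}
u_k&:=p_n'(z)^k\phi^{[k]}(p_nz,q_nw)\longrightarrow f_p^{(k)}(z),\\
v_k&:=q_n'(w)^k\phi^{[-k]}(p_nz,q_nw)\longrightarrow h_q^{(k)}(w).
\end{aligned}
\end{equation}
On $Y_n$ we have $(u_k,v_k)_k\in V$. So $Y_n$ lies in the zero set of a holomorphic function that converges to a nonzero limit, and the $Y_n$ have locally bounded area. By Bishop's theorem \cite{Bi}, a subsequence converges to an analytic subset of $A_{p,q}$ of pure dimension one. We call it a \emph{limit curve}. It contains $(i,-i)$.

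A \emph{leaf} is a triple $(p,q,C)$, where $C$ is an irreducible component of a limit curve. We identify triples that differ by $\Gamma\times\Gamma$, or by an affine change of coordinates in $B\times B$. The frame of a point $(z,w)\in C$ is $(\Gamma pb_z,\Gamma qb_w)$. It lies in $\cK$, and every point of $\cK$ arises in this way. We say that a subset of $\cK$ contains a leaf if it contains all its frames.

We \emph{recenter} a leaf at $(z,w)$ by using $(b_z,b_w)$ to move that point to $(i,-i)$. A recentered limit curve is a limit curve, and by a diagonal argument so is a limit of limit curves. This gives the following compactness property.
\begin{itemize}
\item[$(*)$] Every sequence of recentered leaves has a subsequence converging to a curve through $(i,-i)$ whose components are leaves.
\end{itemize}

\begin{lem}\label{moving}
Both $z$ and $w$ are nonconstant on every leaf $C$, and $z(C)=\HH$.
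\end{lem}

\begin{proof}
Suppose that the limit of the $Y_n$ contains the line $w=w_0$. Put $v_0=\phi(p_nz,q_nw)$ and $\zeta(z)=z/(1+\epsilon zw)$, where $\epsilon=\epsilon_n\to0$. For fixed $w$, \eqref{ladder} becomes $\pp_\zeta v_k=\epsilon C_kv_{k-1}$. Taylor's formula gives
\begin{equation}\label{taylor}
v_k=\sum_{j=0}^k\epsilon^jC_k\cdots C_{k-j+1}\,v_{k-j}(i,w)\frac{(\zeta(z)-\zeta(i))^j}{j!}+\epsilon^kC_k\cdots C_1R_k,
\end{equation}
where
\[R_k=\frac1{k!}\int_i^z(\zeta(z)-\zeta(t))^k\,u_1(t,w)\,dt\longrightarrow f_p^{(-k)}(z).\]

We regard sequences indexed by $n$ as elements of a nonprincipal ultrapower of $\CC$. For a subfield $L$, let $\operatorname{st}L\subset\CC$ be the field of standard parts of its bounded elements. This is a residue field, so passing to it does not increase the transcendence degree of an extension.

Let $L_0$ be a countable subfield containing $i$, $\epsilon$ and $v_0(i,w_0)$. The functions $w$, $v_0(i,w)-v_0(i,w_0)$ and $v_k(i,w)$, $1\le k\le N$, converge to algebraically independent functions of $w$, by Corollary \ref{wild}(2). Take a nonzero polynomial in them over $L_0$ and divide it by its largest coefficient. The result converges to a nonzero function. By Hurwitz's theorem, near $w_0$ it is a finite product $\prod(w-a_j)$ times a function whose limit has a nonzero value $c$ at $w_0$. Let $L_1$ be the countable field generated over $L_0$ by all these $a_j$ and $c$.

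By Corollary \ref{wild}(2), there is a $z_0\in\HH$ such that the $2rN+1$ numbers
\begin{equation}\label{numbers}
z_0,\quad f_p^{(k)}(z_0),\quad f_p^{(-k)}(z_0)\qquad(1\le k\le N)
\end{equation}
are algebraically independent over the countable field $\operatorname{st}L_1$. Choose points of $Y_n$ tending to $(z_0,w_0)$, and let $(z,w)$ be the corresponding point of the ultrapower. Put $L=L_0(w,v_0(i,w),\dots,v_N(i,w))$.

Up to a factor with standard part $1$, each element of $L$ lies in $L_1(w)$. Hence $\operatorname{st}L$ lies in an extension of $\operatorname{st}L_1$ of transcendence degree at most one. On the other hand, \eqref{taylor} shows that
\[\td_LL(z,u_k,R_k:1\le k\le N)\le1+\dim V\le2rN-1.\]
The standard parts of these generators are the numbers \eqref{numbers}. So those numbers have transcendence degree at most $2rN$ over $\operatorname{st}L_1$, a contradiction. The same argument applies to $z$.

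A limit curve therefore meets the line $z=i$ properly at $(i,-i)$, and proper intersections persist under perturbation. By $(*)$, there is a fixed radius such that $z(C)$ contains the hyperbolic disc of that radius around each of its points. Thus $z(C)=\HH$.
\end{proof}

\subsection{Linear leaves}

Let $G^*=\{(g,JgJ):g\in G\}$, and define $B^*$ and $U^*$ likewise. A leaf is \emph{linear} if it is the graph of a real affine map from $\HH$ onto $\HH^-$. The frames of a linear leaf form a $B^*$-orbit. Let $\cD$ be the set of points whose $B^*$-orbit lies in $\cK$. For $\sigma\in\Comm(\Gamma)$ of negative determinant, consider the closed $G^*$-orbit
\[D_\sigma=\{(\Gamma g,\Gamma\sigma gJ):g\in G\}.\]

\begin{lem}\label{finite}
The set $\cD$ is a finite, possibly empty, union of sets $D_\sigma$.
\end{lem}

\begin{proof}
It is closed and $B^*$-invariant. It is not all of $(\GG)^2$, since $(i,-i)\in A_{p,q}$ for every point of $\cK$.

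By Ratner's theorem \cite{Ra2}, the closure of a $U^*$-orbit in $\cD$ is a finite volume orbit of a connected subgroup. This subgroup surjects onto both factors, because the horocycle flow is minimal. So it is the graph of an automorphism, and the orbit is $\{(\Gamma g,\Gamma\sigma gJu):g\in G\}$ with $u\in U$ and $\sigma$ as above. If $u\ne1$, then dilations move $u$ through a half line of $U$. Half horocycles are dense, so $\cD$ would be everything.

Thus $\cD$ is a union of sets $D_\sigma$. Since $G^*$ is a maximal connected subgroup of $G\times G$, the theorem of Mozes and Shah \cite{MS} shows that any infinite family of distinct $D_\sigma$ has dense union.
\end{proof}

Let $\Sigma$ be the union of the corresponding double cosets $\Gamma\sigma\Gamma$. Fix a small open neighborhood $O$ of $1\in G$, and put
\[\cU=\{(\Gamma p,\Gamma q):q^{-1}\sigma pJ\in O\text{ for some }\sigma\in\Sigma\}.\]
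This is an open neighborhood of $\cD$. For $O$ small enough, $\sigma$ is unique and locally constant in $(p,q)$.

At a point of $\Gamma Y$ whose frame lies in $\cU$, define
\[m=\log\frac{|w-\sigma z|^2}{|\im w|\,|\im\sigma z|}.\]
On a leaf $(p,q,C)$ use the same formula, with $pz$ and $qw$ in place of $z$ and $w$. The function $m$ is uniformly bounded above. Unless it is identically $-\infty$, it satisfies $i\pp\bar\pp m\ge\omega$.

\begin{lem}\label{algebraic}
If $z$ and $w$ are algebraically dependent on a leaf $(p,q,C)$, then the leaf is linear.
\end{lem}

\begin{proof}
Take a general boundary point of $C$ in its Zariski closure. If only one coordinate were real there, recentering at nearby points would produce a leaf on which the other coordinate is constant. So $C$ contains the graph of a function $w(z)$ over a half disc, where $w(z)$ is analytic across the diameter, real on it, and has nonzero derivative.

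Recentered at points approaching the diameter, these graphs converge to the line $w=-z$. So over a smaller half disc all frames lie in $\cU$. The upper bound for $m$ forces $qw=\sigma pz$ on the diameter, hence on $C$.

The functions $\phi_j^\sigma(z,w)=\phi_j(\sigma w,\sigma z)$ are Maass forms for $\Gamma\cap\sigma^{-1}\Gamma\sigma$. On $C$, up to rational factors, $f_p'$ and $h_q'$ are
\[(\pp_z\phi)(pz,p\infty)\quad\text{and}\quad(\pp_z\phi^\sigma)(pz,\sigma^{-1}q\infty).\]
They are differentially dependent, because $C\subset A_{p,q}$. Apply Proposition \ref{two} to a basis of Maass forms for the span of the $\phi_j$ and $\phi_j^\sigma$. It gives $p\infty=\sigma^{-1}q\infty$, so $q^{-1}\sigma p$ is affine.
\end{proof}

\subsection{Nonlinear leaves}

Let $C$ be a leaf and $I\subset\RR$ a compact interval of positive length. Let $\cK(C,I)$ be the set of limits of frames of points $(z_n,w_n)\in C$ for which $z_n$ tends to a point of $I$. It is closed, and by $(*)$ it is a union of leaves.

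\begin{lem}\label{escape}
We have $\cK\not\subset\cU$. If $C$ is a nonlinear leaf, then $\cK(C,I)\not\subset\cU$.
\end{lem}

\begin{proof}
Suppose that $\cK\subset\cU$. Then $m$ is defined and $\Gamma$-invariant on $\Gamma Y\cap\{\rho\ge\rho_0\}$ for some $\rho_0$. It is finite off a discrete set, because $Y$ is not special. The gradient of $\rho$ is bounded, so $-e^{-a\rho}$ is plurisubharmonic for small $a>0$. For $M>0$ the function
\[m-\tfrac12\rho+M(e^{-a\rho_0}-e^{-a\rho})\]
is strictly subharmonic, and it tends to $-\infty$ as $\rho\to\infty$. Its maximum is therefore attained where $\rho=\rho_0$, and so it is bounded independently of $M$. This is absurd.

Now suppose that $\cK(C,I)\subset\cU$. Then $m$ is defined on the part of $C$ over a small closed half disc $Q$ centered in the interior of $I$. This part is nonempty by Lemma \ref{moving}, and $m$ is finite off a discrete set by Lemma \ref{algebraic}. Let $\chi$ be the harmonic measure of the diameter of $Q$. Consider
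\[m-\tfrac12\log\frac{|z+i|^2|w-i|^2}{\im z\,|\im w|}+M\chi(z).\]
It is strictly subharmonic and tends to $-\infty$ outside compact subsets of $\HH\times\HH^-$. Its maximum is attained over the half circle, where $\chi=0$. Letting $M\to\infty$ gives the same contradiction.
\end{proof}

\begin{prop}\label{uncountable}
There are uncountably many nonlinear leaves.
\end{prop}

\begin{proof}
Consider the closed subsets of $\cK$ that are unions of leaves and are not contained in $\cU$. By Lemma \ref{escape}, $\cK$ is one of them. Only finitely many leaves pass through a given frame, so the family is closed under intersections of chains. Let $S$ be a minimal member. By Lemma \ref{escape}, $\cK(C,I)=S$ for every nonlinear leaf $C$ in $S$ and every $I$.

The nonempty open subset $S\setminus\cD$ of $S$ is covered by nonlinear leaves in $S$. Suppose that there are only countably many. By Baire's theorem, one of them, say $(p,q,C)$, has a compact part whose frames contain a nonempty open subset of $S$.

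The group $p^{-1}\Gamma p\cap B$ is trivial or generated by a hyperbolic element. Choose $I$ away from the finite fixed point of that element. As $\cK(C,I)=S$, there are points of $C$ with $z_n$ tending to a point of $I$ whose frames are frames of that compact part. This means that the $z_n$ lie in the translates of a compact subset of $\HH$ under $p^{-1}\Gamma p\cap B$. These translates do not accumulate on $I$, a contradiction.
\end{proof}

\section{Deformations of leaves and the Ax-Schanuel theorem}

We now show that Proposition \ref{uncountable} is untenable.

\subsection{The generic leaf}

For $x\in\RR$ let $g_x(u)=x-1/u$, so that $g_{x+\delta}=g_xn_\delta$. Represent each nonlinear leaf as $(g_x,g_{\tilde x},C)$. For given $(x,\tilde x)$ there are only countably many $C$. Each leaf carries functions $w$, $f'=f_{g_x}'(z)$ and $h'=h_{g_{\tilde x}}'(w)$, with the derivation $\pp=d/dz$.

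Radical differential ideals in finitely many variables satisfy the ascending chain condition, by the Ritt-Raudenbush theorem. So among the radical differential ideals of $\CC(z)\{w,f',h'\}$ that vanish on uncountably many nonlinear leaves, we may choose a maximal one. It is prime. We keep only the leaves on which it vanishes. A differential polynomial outside the ideal vanishes on only countably many of them.

Let $K$ be the fraction field of the quotient, and let $K_0$ be its field of constants. Write $w'=\pp w$, $f^{(k+1)}=\pp f^{(k)}$ and $h^{(k+1)}=\pp h^{(k)}/w'$. Linear dependence over constants is expressed by a Wronskian, so it passes from $K$ to the leaves. Corollary \ref{wild} and Lemma \ref{algebraic} therefore give the following.
\begin{itemize}
\item[(a)] Each of the families $(z,f',f'',\dots)$ and $(w,h',h'',\dots)$ is algebraically independent over $K_0$.
\item[(b)] The elements $z$ and $w$ are algebraically independent over $K_0$.
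\end{itemize}

Since $(f^{(k)},h^{(k)})_k\in V$, the differentials of these elements satisfy two independent linear relations. As at the start of Section \ref{limits}, we obtain a nontrivial relation in $\Omega_{K/\CC}$:
\begin{equation}\label{L}
\sum_{k\ge1}\ell_k\cdot(df^{(k)}-f^{(k+1)}dz)+\sum_{k\ge1}\tilde\ell_k\cdot(dh^{(k)}-h^{(k+1)}dw)=0.
\end{equation}
By (a), both sums have a nonzero coefficient.

Let $\mathfrak p$ be the ideal of polynomial relations over $\CC$ among $z$, $w$ and the $f^{(k)},h^{(k)}$, $k\ge1$. Let $E_z$ and $E_w$ be the formal total derivatives, so that for instance $E_w=\pp_w+\sum h^{(k+1)}\cdot\pp/\pp h^{(k)}$. There is a $P_1\in\mathfrak p$ with $E_wP_1\notin\mathfrak p$. Otherwise every element of $\mathfrak p$ would vanish to infinite order along a leaf, hence on $\HH\times\HH^-$, contrary to Corollary \ref{wild}. From $E_zP_1+w'E_wP_1=0$ we see that $z$, $w$ and the $f^{(k)},h^{(k)}$ generate the field $K$.

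\subsection{A transverse derivation}

Put
\[\cF_k(f)=z^2f^{(k+1)}+2kzf^{(k)}+C_kf^{(k-1)},\]
and define $\cF_k(h)$ in the same way with $w$. Note that $\pp\cF_k(f)=\cF_{k+1}(f)$. For a derivation $D$, write
\[\delta_Dh^{(k)}=Dh^{(k)}-h^{(k+1)}Dw.\]

\begin{lem}\label{tangent}
There are a $\CC$-derivation $D$ of $K$ and $(\beta,\tilde\beta)\in K^2\setminus\{0\}$ such that
\begin{equation}\label{D}
Dz=0,\qquad Df^{(k)}=\beta\cF_k(f),\qquad\delta_Dh^{(k)}=\tilde\beta\cF_k(h)\qquad(k\ge2).
\end{equation}
\end{lem}

\begin{proof}
Each $P\in\mathfrak p$ imposes a linear equation on the unknowns $\beta$, $\tilde\beta$, $Df'$, $\delta_Dh'$ and $Dw$. Suppose that these equations force $\beta=\tilde\beta=0$. Then there are $P_1,\dots,P_s\in\mathfrak p$ and $Q\notin\mathfrak p$ such that, modulo $\mathfrak p$, both $Q\beta$ and $Q\tilde\beta$ are combinations of the corresponding equations with polynomial coefficients.

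For some $z_0\in\mathbb Q(i)\cap\HH$, uncountably many of our leaves have a point $(z_0,w)$ at which $Q\,E_wP_1\ne0$. This gives uncountably many triples $(x,\tilde x,w)$ with distinct pairs $(x,\tilde x)$. Fix one that is a limit of others. Let $(\Delta x,\Delta\tilde x,\Delta w)\to0$ be the differences, and put $\delta=|\Delta x|+|\Delta\tilde x|$.

The polynomial $P_1$ vanishes at both points and $E_wP_1\ne0$. So \eqref{variation} gives $\Delta w=O(\delta\log\delta^{-1})$. By \eqref{variation} again, all coordinates change by $O(\delta\log\delta^{-1})$. Up to $o(\delta)$, their differences satisfy \eqref{D} with $(\beta,\tilde\beta)=(\Delta x,\Delta\tilde x)$, since the constant $c$ only affects $k=1$. By Taylor's formula they also satisfy the linearized equations of $P_1,\dots,P_s$ up to $o(\delta)$. As $Q\ne0$, we conclude that $\delta=o(\delta)$, a contradiction.
\end{proof}

Replacing $D$ by $D-(Dw/w')\pp$ exchanges the roles of $z$ and $w$. So we may assume that $\beta\ne0$.

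We now adjoin elements $f^{(k)}$ and $h^{(k)}$ for $k=0,-1,\dots$, with $\pp f^{(k)}=f^{(k+1)}$ and $\pp h^{(k)}=w'h^{(k+1)}$. At each step we use an existing primitive if there is one, and a new transcendental otherwise. The resulting field $\tilde K$ still has constants $K_0$. The expressions $\cF_k$ now make sense for all $k\in\ZZ$.

\begin{lem}\label{X}
There is a derivation $X$ of $\tilde K$ that commutes with $\pp$ and satisfies $Xz=0$ and
\begin{equation}\label{Xformula}
Xf^{(k)}=\beta\cF_k(f)+a_k(z),\qquad\delta_Xh^{(k)}=\tilde\beta\cF_k(h)+\tilde a_k(w)\qquad(k\in\ZZ).
\end{equation}
Here $\beta,\tilde\beta\in K_0$ and $\beta\ne0$, while $a_k$ and $\tilde a_k$ are vectors of polynomials over $K_0$ with $a_k'=a_{k+1}$ and $\tilde a_k'=\tilde a_{k+1}$.
\end{lem}

\begin{proof}
Consider the $\tilde K$-vector space of $\CC$-derivations $D:K\to\tilde K$ satisfying \eqref{D} for some $\beta,\tilde\beta\in\tilde K$. Attach to $D$ the coordinates
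\[\beta,\qquad\tilde\beta,\qquad Df'-\beta\cF_1(f),\qquad\delta_Dh'-\tilde\beta\cF_1(h).\]
They determine $D$, because $P_1$ determines $Dw$. A direct computation shows that $[\pp,D]$ belongs to the same space, and that its coordinates are the derivatives of those of $D$. Hence the reduced echelon basis has constant coordinates, and its members commute with $\pp$. One of them has $\beta\ne0$. Call it $X$. It satisfies \eqref{Xformula} for $k\ge1$.

Extend $X$ one primitive at a time. If the primitive is a new transcendental, define $X$ on it by \eqref{Xformula}, which preserves commutation with $\pp$. Otherwise both sides of \eqref{Xformula} have the same derivative, and we adjust the constant term of $a_k$ or $\tilde a_k$.
\end{proof}

\subsection{Relations among the primitives}

Let $\cR$ be the $K_0$-vector space of pairs $(\pi,\tilde\pi)\in K_0[z]^r\times K_0[w]^r$ such that
\[\pi\cdot f'+w'\,\tilde\pi\cdot h'\in\pp K.\]
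The next lemma is where we use that the leaves are not algebraic.

\begin{lem}\label{R}
The space $\cR$ is finite dimensional.
\end{lem}

\begin{proof}
Under the Lie derivative, $\Omega=\Omega_{K/K_0(z)}$ is a finitely generated left module over the ring of differential operators $K[\pp]$. Put $\theta=dh'-h''dw$. We have
\[d(w'\tilde\pi\cdot h')=\pp\big((\tilde\pi\cdot h')\,dw\big)+w'\tilde\pi\cdot\theta.\]
So every $(\pi,\tilde\pi)\in\cR$ satisfies
\begin{equation}\label{exact}
\pi\cdot df'+w'\tilde\pi\cdot\theta\in\pp\Omega.
\end{equation}

By (a), the $df_j'$ are linearly independent over $K[\pp]$. Extend them to a basis over the skew field of fractions, project onto their span, and clear denominators on the right. This gives a homomorphism $\Omega\to K[\pp]^r$ that sends each $df_j'$ to $Te_j$, for a single nonzero operator $T$. Let $(T_{lj})_j$ be the image of $\theta_l$.

An operator in $\pp K[\pp]$ has a formal adjoint that kills $1$. So \eqref{exact} gives
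\[T^*(\pi_j)=-\sum_lT_{lj}^*(w'\tilde\pi_l).\]
The left side lies in a fixed finitely generated $K_0[z]$-module $N_1\subset K$. The right side lies in a fixed finitely generated $K_0[w]$-module $N_2\subset K$.

We claim that $N_1\cap N_2$ has finite dimension over $K_0$. Consider the $K_0(z)$-algebra generated by $w$ and the generators of $N_1$ and $N_2$. Among its homomorphisms to $K_0(z)^{alg}$, those sending $w$ into $K_0$ are Zariski dense, by (b). So finitely many of these are jointly injective on the finite dimensional $K_0(z)$-space spanned by $N_1$. Each of them maps $N_2$ to a finite dimensional $K_0$-space. This proves the claim.

The kernel of $T^*$ is finite dimensional, so $\pi$ ranges over a finite dimensional space. By symmetry, so does $\tilde\pi$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{AS}]
The field $\tilde K$ is generated over $K$ by primitives of the elements $\pi\cdot f'+w'\tilde\pi\cdot h'$. By Fact \ref{ost}, every $K_0$-linear form on the pairs $(\pi,\tilde\pi)$ that vanishes on $\cR$ defines a derivation of $\tilde K$ over $K$. This derivation sends each primitive to the corresponding constant, and it commutes with $\pp$.

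By Lemma \ref{R}, we can fix an integer $e\geq0$ larger than the degree of every $\pi$ occurring in $\cR$. Let $c\in K_0^r$ be arbitrary. Choosing a form that depends only on the coefficient of $z^e$ in $\pi$, we get a derivation $A_0$ with
\[A_0h^{(k)}=0\quad(k\in\ZZ),\qquad A_0f^{(k)}=0\quad(k>-e),\qquad A_0f^{(-e)}=c.\]

Define $A_{n+1}=[A_n,X]$. Since $X$ preserves $K_0(z)$, every $A_n$ kills $K_0(z)$. By \eqref{Xformula} and induction, $A_nf^{(k)}=0$ for $k>n-e$, and
\[A_nf^{(n-e)}=\beta^nC_{n-e}\cdots C_{1-e}\,c.\]

We also have $\delta_{A_n}h^{(k)}=0$ for all $k$. Indeed, suppose that this holds for $n$. On polynomials over $K_0$ in $w$ and the $h^{(k)}$, the derivation $A_n$ then acts as $(A_nw)E_w$. The derivation $X$ acts as $(Xw)E_w+X^v$, where $X^vw=0$ and $X^vh^{(k)}=\tilde\beta\cF_k(h)+\tilde a_k(w)$. Since $X^v$ commutes with $E_w$, the bracket acts as a multiple of $E_w$.

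Let $k$ be the largest index with $\ell_k\ne0$ in \eqref{L}. Contracting \eqref{L} with $A_{k+e}$ gives
\[\beta^{k+e}\,\ell_k\cdot\big(C_k\cdots C_{1-e}\,c\big)=0.\]
The matrices are invertible, $\beta\ne0$, and $c$ is arbitrary. So $\ell_k=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{real}]
Complexify the arc by $z=x+i\eta(x)$ and $w=x-i\eta(x)$. Both coordinates are nonconstant. If $w=\sigma z$ were a special curve containing it, then the orientation reversing isometry $z\mapsto\overline{\sigma z}$ would fix the arc, and the arc would lie on a mirror. So Theorem \ref{AS} applies.

A real arc is not characteristic for the eigenvalue equation. Hence, on the arc, every derivative of $\phi$ of order at most $N$ is algebraic over the field generated by $x$ and the derivatives of order at most $N$ of $\eta$, $\phi_j$ and $\pp_\nu\phi_j$. This field therefore has transcendence degree at least $2rN$ for every $N$. So the differential transcendence degree is at least $2r$, and (1) and (2) follow.
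\end{proof}

\end{document}
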